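\documentclass[a4paper,10pt,leqno]{amsart}

\usepackage{amsmath,amssymb}
\usepackage{microtype}
\usepackage{hyperref}

\title[The Farrell-Jones conjecture via the Margulis lemma]
{The Farrell-Jones conjecture for lattices in Lie groups via the Margulis lemma}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand*{\Z}{\mathbb Z}
\newcommand*{\Q}{\mathbb Q}
\newcommand*{\R}{\mathbb R}
\newcommand*{\FJ}{\mathfrak{FJ}}
\newcommand*{\GL}{\textup{GL}}
\newcommand*{\Aut}{\textup{Aut}}
\newcommand*{\eps}{\varepsilon}

\begin{document}

\begin{abstract}
Kammeyer, L\"uck and R\"uping showed that lattices in virtually connected Lie groups
satisfy the Farrell-Jones conjecture in $K$- and $L$-theory, with coefficients in additive
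categories and with finite wreath products. We give a direct proof which needs no
rigidity, no arithmeticity, no reduction theory and no prior knowledge of the conjecture
for $\GL(n,\Z)$ or $\GL(n,\Q)$. It applies to all discrete subgroups.
\end{abstract}

\maketitle

\section*{Introduction}

\noindent According to the Farrell-Jones conjecture~\cite{FJ93}, the algebraic $K$- and
$L$-theory of a group ring can be assembled from the virtually cyclic subgroups. It has
the Borel and Novikov conjectures among its consequences; see~\cite{BartelsICM} for a
survey. We write $\FJ$ for the class of groups $\Gamma$ such that, for every finite group
$F$, the wreath product $\Gamma\wr F$ satisfies the $K$- and the $L$-theoretic conjecture
with coefficients in additive categories~\cite[Definition~6.1]{BLRR}. A Lie group with
finitely many components is said to be \emph{virtually connected}.

\begin{theorem}[Discrete subgroups of virtually connected Lie groups]\label{thm:main}
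Every lattice in a virtually connected Lie group belongs to $\FJ$. More generally, so does
every discrete subgroup of such a group.
\end{theorem}

\noindent For cocompact lattices this is due to Bartels, Farrell and L\"uck~\cite{BFL},
and for all lattices to Kammeyer, L\"uck and R\"uping~\cite{KLR}. The proof in~\cite{KLR}
uses the structure theory of lattices to reach an irreducible lattice in a semisimple
group. After setting aside $\textup{PSL}(2,\R)$ and $\textup{PSL}(2,\mathbb C)$, it embeds
the lattice in $\GL(n,\Q)$ by means of finite generation and the vanishing theorems for
$H^1(\Gamma,\mathfrak g)$. It concludes with R\"uping's theorem
$\GL(n,\Q)\in\FJ$~\cite{Rueping}, which in turn rests on $S$-arithmetic reduction theory
and on the covering theorems for flow spaces in~\cite{BLflow,BLRcover}. Alternatively, one
can combine Margulis' arithmeticity theorem with $\GL(n,\Z)\in\FJ$~\cite{BLRR} in higher
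rank, as noted in~\cite{KLR}, and use Bartels' theorem on relatively hyperbolic
groups~\cite{BartelsRel} in rank one.

The proof below is simpler in that it dispenses with all of these results. In their place
stand two elementary lemmas on the geodesic flow, proved in full in
Section~\ref{sec:flow} by the pigeonhole principle. They reduce the conjecture for a
discrete linear group to the normalizers of nonzero nilpotent subalgebras. In a semisimple
group these normalizers have smaller dimension, so that induction finishes the proof.
About $\FJ$ we quote only the inheritance properties, the solvable case and the standard
transfer criterion, on all of which the earlier proof depends as well. About discrete
groups we quote only the Margulis lemma, Selberg's lemma and a classical theorem of
Auslander.

The closest earlier work is the following. Farrell and Jones~\cite{FJ98} treated
torsionfree discrete subgroups of $\GL(n,\R)$ with coefficients in $\Z$, in $L$-theory and
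in $K$-theory of degree at most one. The plan of covering a neighborhood of infinity by
sets with smaller stabilizers and then arguing by induction comes from~\cite{BLRR}, where
the sets are supplied by Grayson's reduction theory. The passage from covers of a flow
space to the conjecture goes back to Farrell and Jones, and we
follow~\cite{BLflow,WegnerCAT}. To our knowledge the second assertion of
Theorem~\ref{thm:main} is new. Theorem~\ref{thm:general} extends it to locally compact
groups.

\section{Known results about the Farrell-Jones conjecture}

\noindent The two theorems of this section contain everything that we assume about $\FJ$.

\begin{theorem}[Solvable groups and inheritance]\label{thm:known}\leavevmode
\begin{enumerate}
\item\label{known:solv} Solvable groups belong to $\FJ$.
\item\label{known:sub} Membership in $\FJ$ passes to subgroups, to overgroups of finite
index and to directed unions.
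\item\label{known:ext} Let $p\colon\Gamma\to Q$ be an epimorphism with $Q\in\FJ$. If
$p^{-1}(Z)\in\FJ$ whenever $Z\subset Q$ is trivial or infinite cyclic, then
$\Gamma\in\FJ$. In particular, this holds if $\ker p$ is solvable or finite.
\end{enumerate}
\end{theorem}

\begin{proof}
All of this is in~\cite{WegnerSolv}. The first item is its main result, proved there with
wreath products, and the others are collected in its Section~2.3.
\end{proof}

An \emph{$\FJ$-cover} of a $\Gamma$-space is a $\Gamma$-invariant cover by nonempty open
sets $U$ such that every translate $\gamma U$ is equal to or disjoint from $U$, and such
that the stabilizer of $U$ belongs to $\FJ$. It has \emph{multiplicity} at most $N$ if no
point lies in more than $N$ members.

Let $X$ be a Hadamard manifold, that is, a complete simply connected Riemannian manifold
of nonpositive curvature. For $R>0$, an \emph{$R$-move} changes a pair
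$(a,x)\in X\times X$ in one of two ways.
\begin{itemize}
\item[(I)] The point $x$ stays fixed and $a$ moves a distance of at most one.
\item[(II)] The point $a$ stays fixed and $x$ moves a distance of at most one along the
geodesic ray from $a$ through $x$, in either direction. This is allowed only if
$d(a,x)\ge R$ both before and after the move.
\end{itemize}
We use the criterion of Bartels--L\"uck~\cite{BLborel}, Wegner~\cite{WegnerCAT} and
Bartels--L\"uck--Reich--R\"uping~\cite{BLRR} in the following special case.

\begin{theorem}[Transfer criterion]\label{thm:transfer}
Let a finitely generated group $\Gamma$ act isometrically on a Hadamard manifold $X$.
Suppose there is a number $N$ with the following property. For every integer $\ell\ge1$
there are $R>0$ and an $\FJ$-cover of $X\times X$ of multiplicity at most $N$ such that,
for each $(a,x)$, a single member contains all pairs reachable from $(a,x)$ by at most
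$\ell$ successive $R$-moves. Then $\Gamma\in\FJ$.
\end{theorem}

\begin{proof}
A group belongs to $\FJ$ if it is strongly transfer reducible over the family of its
subgroups in $\FJ$; see~\cite[Theorem~5.1]{BLRR} and, for this formulation,
\cite[Section~2.3]{WegnerSolv}. We only have to match our hypothesis with the
definition~\cite[Definition~3.1]{WegnerCAT}. Given a finite symmetric set
$S\subset\Gamma$ containing $1$ and natural numbers $j,k$, the definition asks for a
strong homotopy action $\Psi$ on a compact contractible space $B$, for which a disk of
fixed dimension is admissible, and for an $\FJ$-cover of $\Gamma\times B$ such that each
of the sets $S^j_{\Psi,S,k}(g,y)$ recalled below lies in a member. Here $\Gamma$ acts on
the first factor, and the multiplicity must be bounded independently of $S,j,k$.

As in~\cite[Remark~2.2 and proof of Theorem~3.4]{WegnerCAT}, let $B$ be the closed
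$R$-ball about a point $o\in X$, let $H_t$ be the radial deformation retraction with
$H_1=\textup{id}_X$ and $H_0(X)=B$, and take
\[
\Psi(g_k,t_k,\dots,t_1,g_0,y)=H_0\,g_k\,H_{t_k}\,g_{k-1}\cdots H_{t_1}\,g_0\,y .
\]
If $(h,z)\in S^1_{\Psi,S,k}(g,y)$, then by definition $(g,y)$ and $(h,z)$ have a common
image under two maps of the form
\[
(g,y)\longmapsto\bigl(g g_0^{-1}\cdots g_k^{-1},\,\Psi(g_k,t_k,\dots,t_1,g_0,y)\bigr),
\qquad g_i\in S .
\]
The sets $S^j_{\Psi,S,k}$ arise by iterating this relation $j$ times. Each such map is
composed of $k+1$ steps $(g,y)\mapsto(gs^{-1},sy)$ and $k+1$ steps
$(g,y)\mapsto(g,H_ty)$ in $\Gamma\times X$. Let $b\ge\max_{s\in S}d(o,so)$ be an integer.
Under the equivariant map $\iota(g,y)=(go,gy)$, a step of the first kind becomes at most
$b$ moves of type~(I), and a step of the second kind at most $(k+1)b$ moves of type~(II).
Moves are reversible. Hence every point of $\iota(S^j_{\Psi,S,k}(g,y))$ is reachable from
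$\iota(g,y)$ by at most $\ell$ moves, where $\ell$ depends on $S,j,k$ but not on $R$.
Choose $R$ and the cover for this $\ell$, and pull the cover back along $\iota$.
\end{proof}

\section{Some preliminaries about the geodesic flow and discrete subgroups of
\texorpdfstring{$\GL(n,\R)$}{GL(n,R)}}\label{sec:flow}

\noindent Throughout this section $\Gamma\subset\GL(n,\R)$ is discrete and torsionfree. It
acts freely, properly and isometrically on the homogeneous Hadamard manifold
$X=\GL(n,\R)/\textup O(n)$, see~\cite[Chapter~II.10]{BH}. Let $SX$ be the space of unit
speed geodesics $c\colon\R\to X$, with the metric
\[
d(c,c')=\max\{d(c(0),c'(0)),\,d(c(1),c'(1))\}.
\]
Thus $SX$ is a subspace of $X\times X$. We write $B(c,r)$ for its open balls and put
$m=2\dim X$. The geodesic flow $(\Phi_tc)(s)=c(s+t)$ commutes with the isometric action of
$\GL(n,\R)$ and satisfies $d(\Phi_sc,\Phi_tc)=|s-t|$. We need three standard facts.
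\begin{itemize}
\item[(F1)] For every $r>0$, the maps $\Phi_t$ with $|t|\le r$ have a common Lipschitz
constant.
\item[(F2)] For every $r>0$ there is a constant $A$ such that, for $0<\eta\le1$, an
$\eta$-separated subset of $SX$ has at most $A\eta^{-m}$ points in any ball of radius $r$.
Here \emph{$\eta$-separated} means that distinct points have distance at least $\eta$.
\item[(F3)] There is $\mu\in(0,1]$ such that, for every $x\in X$, the elements
$\gamma\in\Gamma$ with $d(\gamma x,x)<\mu$ generate a virtually nilpotent group.
\end{itemize}
For pairs of geodesics at distance at least one, (F1) follows from the triangle
inequality. All other pairs can be moved into a fixed compact set by $\GL(n,\R)$, and
there it follows from smoothness of the flow. For (F2), compare the volumes of disjoint
$\eta/2$-balls in $X\times X$ with that of an $(r+1)$-ball. Fact~(F3) is the Margulis
lemma~\cite[\S8]{BGS}.

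For a subgroup $\Lambda\subset\Gamma$, let $\mathfrak l(\Lambda)$ be the Lie algebra of
its Zariski closure in $\GL(n,\R)$. It grows with $\Lambda$, and it is nilpotent if
$\Lambda$ is virtually nilpotent. It is nonzero if $\Lambda\ne1$, because $\Lambda$ is
then infinite. A \emph{label} is either a point of $SX$ or a nonzero nilpotent subalgebra
of $\mathfrak l(\Gamma)$. The group $\Gamma$ acts on the labels, by conjugation in the
second case. A \emph{labeling} is a $\Gamma$-equivariant map from a $\Gamma$-invariant
subset of $SX$ to the set of labels. No continuity is required. When we call a labeling
\emph{constant} on a set, we mean in particular that it is defined there.

\begin{proposition}\label{prop:labels}
For every $\alpha\ge1$ there are $\delta>0$ and $2n^2+9(m+1)$ labelings such that, for
every $c\in SX$, one of them is constant on the open tube
\[
T_\delta(c)=\{c'\in SX\mid d(\Phi_\tau c,c')<\delta\text{ for some }|\tau|\le\alpha\}.
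\]
\end{proposition}

\noindent The idea is as follows. If a geodesic soon returns very close to itself modulo
$\Gamma$, then the elements responsible for this determine a nilpotent subalgebra, which
serves as a label. Otherwise we can place widely spaced markers along the geodesic and use
a nearby marker as a label.

Fix $\alpha\ge1$ and let $C\ge1$ be a Lipschitz constant for all $\Phi_t$ with
$|t|\le5\alpha$. For $\eps>0$ consider the $\Gamma$-invariant set
\[
Y_\eps=\{c\in SX\mid d(\gamma c,\Phi_tc)\ge\eps
\text{ for all }\gamma\in\Gamma\setminus\{1\}\text{ and }|t|\le5\alpha\}.
\]
Proposition~\ref{prop:labels} follows at once from the next two lemmas, by taking the
smaller of the two tube radii.

\begin{lemma}\label{lem:recurrent}
There are $\eps\in(0,1]$ and $2n^2$ labelings such that, for every $c\notin Y_\eps$, one
of them is constant on $T_\eps(c)$.
\end{lemma}

\begin{proof}
Put $u=n^2$, $\eps_k=\mu(4C^2)^{-k}$ and $\eps=\eps_{4u+1}$. For $b\in\{0,5\alpha\}$ define
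\[
|\gamma|^b_c=\min_{|t|\le b}d(\gamma c,\Phi_tc),\qquad
\Gamma^b_k(c)=\bigl\langle\gamma\in\Gamma\bigm| |\gamma|^b_c<\eps_k\bigr\rangle .
\]
These groups decrease as $k$ grows. As a function of $c$, the number $|\gamma|^b_c$ is
$2C$-Lipschitz, and flowing for a time in $[-\alpha,\alpha]$ multiplies it by at most $C$.
For $c'\in T_\eps(c)$ we thus have $|\gamma|^b_{c'}\le C|\gamma|^b_c+2C\eps$ and
$|\gamma|^b_c\le C|\gamma|^b_{c'}+2C^2\eps$. Therefore
\begin{equation}\label{eq:sandwich}
\Gamma^b_{k+1}(c)\subset\Gamma^b_k(c')\subset\Gamma^b_{k-1}(c)
\qquad\text{for }c'\in T_\eps(c),\ 1\le k\le4u .
\end{equation}
Our labelings are the maps $c\mapsto\mathfrak l(\Gamma^b_k(c))$ with $b=0$ and
$k=1,3,\dots,2u-1$, and with $b=5\alpha$ and $k=2u+2,2u+4,\dots,4u$. Each is defined
wherever its value is nonzero and nilpotent.

Let $c\notin Y_\eps$. If $\Gamma^0_{2u}(c)\ne1$, then by (F3) the groups $\Gamma^0_k(c)$
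with $k=0,2,\dots,2u$ are nontrivial and virtually nilpotent.

Suppose instead that $\Gamma^0_{2u}(c)=1$. Let $\gamma,\gamma'$ be two of the defining
generators of $\Gamma^{5\alpha}_{2u+1}(c)$, with minimizing times $t,t'$. Then
\[
d(\gamma\gamma'c,\Phi_{t+t'}c)
\le d(\gamma'c,\Phi_{t'}c)+d(\Phi_{t'}\gamma c,\Phi_{t'}\Phi_tc)
<(1+C)\eps_{2u+1}\le\tfrac12\eps_{2u},
\]
and the same holds for $\gamma'\gamma$. So $(\gamma'\gamma)^{-1}\gamma\gamma'$ lies in
$\Gamma^0_{2u}(c)$, which means that $\gamma$ and $\gamma'$ commute. Thus the groups
$\Gamma^{5\alpha}_k(c)$ with $k=2u+1,2u+3,\dots,4u+1$ are abelian. They are nontrivial
because $c\notin Y_\eps$.

In both cases, applying $\mathfrak l$ gives a chain of $u+1$ nilpotent subalgebras with
dimensions in $\{1,\dots,u\}$. Two consecutive ones coincide, say
$\mathfrak l(\Gamma^b_{k-1}(c))=\mathfrak l(\Gamma^b_{k+1}(c))$. By~\eqref{eq:sandwich}
the labeling with indices $b,k$ is constant on $T_\eps(c)$.
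\end{proof}

\begin{lemma}\label{lem:markers}
For every $\eps\in(0,1]$ there are $\delta>0$ and $9(m+1)$ labelings such that, for every
$c\in Y_\eps$, one of them is constant on $T_\delta(c)$.
\end{lemma}

\begin{proof}
For $0<\eta\le\eps$, call a maximal $\Gamma$-invariant $\eta$-separated subset of $Y_\eps$
an \emph{$\eta$-net}. Every point of $Y_\eps$ is at distance less than $\eta$ from such a
net, since otherwise its orbit, which is $\eps$-separated, could be added.

Put $\rho=\eps/(8C)\le1/8$ and choose a $\rho$-net $D$. Join two distinct $\Gamma$-orbits
in $D$ by an edge if they contain points at distance at most $4\alpha$. By (F2) this graph
has bounded degree. So we can color the orbits, and with them the points of $D$, by
finitely many colors $1,\dots,K$ such that adjacent orbits have different colors. Put
$L=4\alpha K+1$. For $p\in D$ consider the flow invariant function
\[
f_p(c)=\min_{t\in\R}d(p,\Phi_tc).
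\]
On a ball $B(p,s)$ only the times $|t|\le2s$ matter. Hence by (F1) there is $C'\ge C$ such
that every $f_p$ is $C'$-Lipschitz on $B(p,L+\alpha+1)$. Set $\delta=\rho/(4C'q)$, where
$q$ is a large integer to be chosen in Step~2.

Given a $\Gamma$-invariant function $r\colon D\to(\rho,2\rho)$, we say that a geodesic $c$
\emph{meets} $p\in D$ if $f_p(c)<r(p)$. We call $c\in Y_\eps$ \emph{stable} for $r$ if all
geodesics in $T_\delta(c)$ meet the same points of $D\cap B(c,L)$. Two steps now prove the
lemma.

\smallskip
\emph{Step 1. For each $r$ there are nine labelings such that, whenever $c$ is stable for
$r$, one of them is constant on $T_\delta(c)$.}

Suppose a geodesic $c$ meets two distinct points $p,p'\in D$ with $d(p,p')\le4\alpha$. We
claim that their colors differ. Choose $s,t$ with $d(p,\Phi_sc)<2\rho$ and
$d(p',\Phi_{s+t}c)<2\rho$. Then $|t|\le4\alpha+4\rho\le5\alpha$ and
$d(p',\Phi_tp)<2\rho+2C\rho<\eps$. As $p\in Y_\eps$, the points $p,p'$ lie in different
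orbits. These orbits are adjacent, which proves the claim.

Define the \emph{markers} of $c$ by induction on the color: a point $p\in D$ is a marker
if $c$ meets $p$ and no marker of smaller color is at distance at most $4\alpha$ from $p$.
Every point that $c$ meets is at distance at most $4\alpha$ from a marker. By the claim,
distinct markers are more than $4\alpha$ apart. By induction, whether a point $p$ of color
$k$ is a marker depends only on which points at distance at most $4\alpha(k-1)$ from $p$
are met by $c$. For $i=-4,\dots,4$ let $\lambda_i(c)$ be the marker $p$ of $c$ with
$d(p,\Phi_{i\alpha}c)\le2\alpha$, if there is one. It is then unique. All of this is
$\Gamma$-equivariant, so the $\lambda_i$ are labelings.

Now let $c$ be stable. It lies in $Y_\eps$, so it meets a point of $D\cap B(c,\rho)$, and
hence it has a marker $p$ with $d(c,p)<4\alpha+\rho$. Since $4\alpha K+\rho<L$, stability
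shows that $p$ is a marker of every $c'\in T_\delta(c)$. Choose $t$ with
$d(p,\Phi_tc)<2\rho$. Then $|t|<4\alpha+3\rho$, so $|t-i\alpha|\le\alpha/2$ for some
$i\in\{-4,\dots,4\}$. If $d(\Phi_\tau c,c')<\delta$ and $|\tau|\le\alpha$, we get
\[
d(p,\Phi_{i\alpha}c')<2\rho+|t-i\alpha-\tau|+C\delta\le3\rho+\tfrac32\alpha<2\alpha .
\]
Thus $\lambda_i$ has the constant value $p$ on $T_\delta(c)$.

\smallskip
\emph{Step 2. If $q$ is large, there are functions $r_0,\dots,r_m$ such that every
$c\in Y_\eps$ is stable for one of them.}

Divide $[\rho,2\rho)$ into $q$ half-open intervals of length $\rho/q=4C'\delta$. Starting
from a $\delta$-net $E_0$, we construct $\Gamma$-invariant sets
$E_0\supset E_1\supset\dots\supset E_{m+1}$. Given $E_j$ and $p\in D$, let $I_j(p)$ be the
interval which contains $f_p(e)$ for the fewest $e\in E_j\cap B(p,L+1)$, the leftmost one
in case of a tie. It depends only on the orbit of $p$. Let $r_j(p)$ be its midpoint and
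put
\[
E_{j+1}=\{e\in E_j\mid f_p(e)\in I_j(p)\text{ for some }p\in D\cap B(e,L+1)\}.
\]

Let $\nu_j$ be the largest number of points of $E_j$ in a ball of radius $L+1$, and let
$M$ be the largest number of points of $D$ in a ball of radius $2L+2$. By the pigeonhole
principle each $p$ contributes at most $\nu_j/q$ points to $E_{j+1}$, all of them in
$B(p,L+1)$. Hence $\nu_{j+1}\le M\nu_j/q$. By (F2), $M$ is finite and $\nu_0\le A'q^m$,
where neither $M$ nor $A'$ depends on $q$. So $\nu_{m+1}\le A'M^{m+1}/q$, and for large
$q$ the set $E_{m+1}$ is empty.

Given $c\in Y_\eps$, choose $e\in E_0$ with $d(c,e)<\delta$, and let $j\le m$ be such that
$e\in E_j\setminus E_{j+1}$. Let $p\in D\cap B(c,L)$. Then $f_p(e)\notin I_j(p)$, so that
$|f_p(e)-r_j(p)|\ge2C'\delta$. On the other hand, if $d(\Phi_\tau c,c')<\delta$ and
$|\tau|\le\alpha$, the flow invariance of $f_p$ gives
\[
|f_p(c')-f_p(e)|\le|f_p(c')-f_p(\Phi_\tau c)|+|f_p(c)-f_p(e)|<2C'\delta .
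\]
So, with respect to $r_j$, the geodesic $c'$ meets $p$ if and only if $e$ does. Thus $c$
is stable for $r_j$.
\end{proof}

\begin{remark}
The greedy choice in Step~1 is the one in Krieger's marker lemma~\cite{Krieger}. Similar
choices, combined with general position or dimension theory, produce the long thin covers
in~\cite{BartelsRel,KR}; see also~\cite{BLRcover}. Comparing groups of short elements at
several scales, as in Lemma~\ref{lem:recurrent}, is a familiar way of applying the
Margulis lemma. The main theorem of Kasprowski and R\"uping~\cite{KR} needs no
cocompactness, but it does not provide a tube radius $\delta$ which is independent of $c$.
That uniformity is usually deduced from cocompactness. Here it comes from the count in
Step~2, which is why our induction need not stay within the class of lattices.
\end{remark}

\section{Proof of Theorem~\ref{thm:main}}

\noindent The labelings reduce the conjecture for a discrete linear group to certain
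normalizers. Once this is established, an induction on the dimension gives the theorem. We
write $N_G(\mathfrak h)$ for the normalizer in a Lie group $G$ of a subalgebra
$\mathfrak h$ of its Lie algebra $\mathfrak g$.

\begin{proposition}\label{prop:normalizers}
Let $G\subset\GL(n,\R)$ be a Zariski closed subgroup and let $\Gamma\subset G$ be a
discrete subgroup. If $\Gamma\cap N_G(\mathfrak h)\in\FJ$ for every nonzero nilpotent
subalgebra $\mathfrak h\subset\mathfrak g$, then $\Gamma\in\FJ$.
\end{proposition}

\begin{proof}
The hypothesis passes to subgroups of $\Gamma$. By Selberg's lemma~\cite{Alperin}, a
finitely generated subgroup of $\GL(n,\R)$ has a torsionfree subgroup of finite index. By
Theorem~\ref{thm:known}~\eqref{known:sub} we may therefore take $\Gamma$ to be finitely
generated and torsionfree. We verify the hypothesis of Theorem~\ref{thm:transfer} for
$X=\GL(n,\R)/\textup O(n)$.

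Given $\ell$, apply Proposition~\ref{prop:labels} with $\alpha=\ell$, and let $\delta$ and
$C$ be as in Section~\ref{sec:flow}. The stabilizer of a label is trivial or one of the
groups $\Gamma\cap N_G(\mathfrak h)$, and the fibers of a single labeling are disjoint.
Hence the nonempty interiors of the fibers of our labelings form an $\FJ$-cover
$\mathcal V$ of $SX$ of multiplicity at most $2n^2+9(m+1)$. Every tube $T_\delta(c)$ lies
in a member of $\mathcal V$.

The manifold $\Gamma\backslash X$ has a cover of multiplicity at most $\dim X+1$ by
connected, evenly covered open sets. The sheets over these form an $\FJ$-cover
$\mathcal W$ of $X$ with trivial stabilizers. For $a\ne x$ let $\varphi(a,x)\in SX$ be the
geodesic which is at $x$ at time zero and at $a$ at time $d(a,x)$. The map $\varphi$ is
continuous and equivariant on the complement of the diagonal. So the nonempty sets among
\[
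X\times W\quad(W\in\mathcal W)\qquad\text{and}\qquad
\varphi^{-1}(V)\quad(V\in\mathcal V)
\]
form an $\FJ$-cover of $X\times X$ whose multiplicity is bounded in terms of $n$ alone.

Choose $R\ge2\ell+1$ so large that $\theta=2/(R-2\ell)$ satisfies $\ell C\theta<\delta$.
Consider a sequence of $j\le\ell$ successive $R$-moves starting at $(a,x)$. Each move
changes the distance between the two coordinates by at most one. If $d(a,x)<R-\ell$, no
move of type~(II) can occur, so the sequence stays in $X\times W$ for any
$W\in\mathcal W$ containing $x$.

If $d(a,x)\ge R-\ell$, the two coordinates remain at distance at least $R-2\ell$. Let
$c_0,\dots,c_j$ be the images of the successive pairs under $\varphi$. A move of type~(II)
gives $c_i=\Phi_{\tau_i}c_{i-1}$ with $|\tau_i|\le1$. For a move of type~(I) put
$\tau_i=0$. In this case $c_{i-1}$ and $c_i$ agree at time zero. If $s\ge R-2\ell$ is the
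distance between the coordinates before the move, the triangle inequality gives
$d(c_{i-1}(s),c_i(s))\le2$. Convexity of the distance function yields
$d(c_{i-1},c_i)\le2/s\le\theta$. So $d(\Phi_{\tau_i}c_{i-1},c_i)\le\theta$ for both types.
Applying $\Phi_{\tau_{i+1}+\dots+\tau_j}$ and summing over $i$, we obtain
\[
d(\Phi_{\tau_1+\dots+\tau_j}c_0,\,c_j)\le\ell C\theta<\delta .
\]
Thus $c_j\in T_\delta(c_0)$. Consequently all pairs reachable from $(a,x)$ by at most
$\ell$ moves lie in $\varphi^{-1}(V)$ for any $V\in\mathcal V$ containing $T_\delta(c_0)$.
\end{proof}

Discreteness can be lost on dividing by the radical, so the induction runs over a slightly
larger class. Call a subgroup of a Lie group \emph{almost discrete} if the identity
component of its closure is solvable. This property passes to subgroups. Auslander's
theorem~\cite[Theorem~8.24]{Raghunathan} states that it is preserved by the projection of
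a Lie group onto its quotient by a closed connected solvable normal subgroup.

\begin{lemma}\label{lem:radical}\leavevmode
\begin{enumerate}
\item\label{rad:comm} A subgroup $\Gamma$ of a Lie group is almost discrete if
$[\Gamma,\Gamma]$ is.
\item\label{rad:sigma} Let $G$ be a connected Lie group and let $\mathfrak s$ be the
quotient of $\mathfrak g$ by its radical. The adjoint action
$\sigma\colon G\to\Aut(\mathfrak s)$ has solvable kernel and maps almost discrete
subgroups to almost discrete subgroups.
\end{enumerate}
\end{lemma}

\begin{proof}
\eqref{rad:comm} Let $H$ be the identity component of $\overline\Gamma$. The group $[H,H]$
is connected and lies in the closure of $[\Gamma,\Gamma]$. So it is solvable, and hence so
is $H$.

\eqref{rad:sigma} Let $S$ be the quotient of $G$ by its radical and let $Z$ be the center
of $S$, which is discrete. Then $\sigma$ is the composite
$G\to S\to S/Z=\Aut(\mathfrak s)^0$, so its kernel is solvable. If $\Gamma\subset G$ is
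almost discrete, then so is its image $\Gamma'\subset S$ by Auslander's theorem, and so is
$\Gamma'Z$ by~\eqref{rad:comm}. The closure of $\Gamma'Z$ is the preimage of the closure
of $\sigma(\Gamma)$ under the covering $S\to S/Z$. Hence the two closures have isomorphic
Lie algebras.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We establish the following stronger statement, in which $\Gamma$ is regarded as an
abstract group when we write $\Gamma\in\FJ$.
\begin{equation}\label{eq:strong}
\text{If $G$ is a virtually connected Lie group and $\Gamma\subset G$ is almost discrete,
then $\Gamma\in\FJ$.}
\end{equation}
Assume inductively that this holds in all dimensions less than $\dim G$. By
Theorem~\ref{thm:known}~\eqref{known:sub} we may take $G$ to be connected. If $G$ is
solvable, which includes the case $\dim G=0$, then
Theorem~\ref{thm:known}~\eqref{known:solv} applies. Otherwise
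Lemma~\ref{lem:radical}~\eqref{rad:sigma} and Theorem~\ref{thm:known}~\eqref{known:ext}
allow us to replace $\Gamma$ by $\sigma(\Gamma)$ and $G$ by $\Aut(\mathfrak s)$. This does
not increase the dimension. Now $G$ is Zariski closed in $\GL(\mathfrak s)$, and
$\mathfrak g\cong\mathfrak s$ is semisimple.

Let $\mathfrak h\subset\mathfrak g$ be a nonzero solvable subalgebra. It is not an ideal,
so $\dim N_G(\mathfrak h)<\dim G$. The group $N_G(\mathfrak h)$ is virtually connected,
because a real algebraic set has finitely many components~\cite[Theorem~3]{Whitney}. The
induction hypothesis gives $\Gamma\cap N_G(\mathfrak h)\in\FJ$.

If $\Gamma$ is discrete, Proposition~\ref{prop:normalizers} now shows $\Gamma\in\FJ$. If
it is not, the Lie algebra $\mathfrak h$ of $\overline\Gamma$ is nonzero, solvable and
normalized by $\Gamma$, so that $\Gamma=\Gamma\cap N_G(\mathfrak h)\in\FJ$.
\end{proof}

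\section{Generalizations}

\noindent Kammeyer, L\"uck and R\"uping~\cite{KLR} also treat lattices in second countable
locally compact Hausdorff groups $G$ for which $\pi_0(G)$ is discrete and belongs to
$\FJ$. Statement~\eqref{eq:strong} yields this result too, again for all discrete
subgroups.

\begin{theorem}[Discrete subgroups of locally compact groups]\label{thm:general}
Let $G$ be a locally compact Hausdorff group, let $G^0$ be the connected component of the
identity, and let $\Gamma\subset G$ be a discrete subgroup. If the image of $\Gamma$ in
$G/G^0$ belongs to $\FJ$, then so does $\Gamma$.
\end{theorem}

\begin{proof}
By the solution of Hilbert's fifth problem~\cite{MZ}, the group $G^0$ has a largest
compact normal subgroup $K$, and $G^0/K$ is a Lie group. Being characteristic in $G^0$,
the group $K$ is normal in $G$. The map $\Gamma\to G/K$ has finite kernel and discrete
image. By Theorem~\ref{thm:known}~\eqref{known:ext} we may thus assume that $G^0$ is a Lie
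group.

The group $\Gamma_0=\Gamma\cap G^0$ belongs to $\FJ$ by Theorem~\ref{thm:main}. By
Theorem~\ref{thm:known}~\eqref{known:ext} it remains to treat the groups $\Delta$ with
$\Gamma_0\subset\Delta\subset\Gamma$ and $\Delta/\Gamma_0\cong\Z$. Conjugation extends the
homomorphism $\sigma\colon G^0\to\Aut(\mathfrak s)$ of Lemma~\ref{lem:radical} to $G$. The
commutator subgroup of $\sigma(\Delta)$ lies in $\sigma(\Gamma_0)$. So $\sigma(\Delta)$ is
almost discrete by the two parts of Lemma~\ref{lem:radical}, and it belongs to $\FJ$
by~\eqref{eq:strong}. The kernel of $\sigma|_\Delta$ is solvable, since its intersection
with $\Gamma_0$ is solvable and the quotient by this intersection is cyclic. Hence
$\Delta\in\FJ$ by Theorem~\ref{thm:known}~\eqref{known:ext}.
\end{proof}

\end{document}
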